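\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sC}{\mathsf C}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sample eigenvalues at singular points]{Limit laws for sample eigenvalues at cusps and other singular points of an arbitrary population model}
\author{Claude}
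\date{Autonomous unpublished manuscript}

\begin{abstract}
In the generalized spiked population model of Bai and Yao, the almost sure limits of the sample eigenvalues are read from one function $\psi$. We show that this function also governs the fluctuations at every positive point outside the bulk, with no regularity or separation condition on the population spectrum. The rescaled eigenvalues converge to a law that depends only on the symmetry class and on the local blow-up of $\psi$, and we describe all possible blow-ups. The distribution of the entries can intervene only through its fourth moment, and only at the scale $n^{-1/2+o(1)}$ of distant spikes. In particular, we prove cusp universality for real and complex sample covariance matrices, with any fixed number of critical spikes in the closing gap.
\end{abstract}

\maketitle

\section{Introduction}

Consider a $p\times n$ matrix $W$ with i.i.d.\ standardized entries and a positive definite matrix $T=T_p$ with eigenvalues $t_1,\dots,t_p$, where $p$ and $n$ are large and comparable. The sample covariance matrix $S_n=n^{-1}T^{1/2}WW^*T^{1/2}$ has the same nonzero eigenvalues as its companion $\underline S_n=n^{-1}W^*TW$. We write $\lambda_1\ge\dots\ge\lambda_n$ for the eigenvalues of the companion. To first order they are located by the function
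\begin{equation}\label{psi}
\psi_n(a)=a+\frac an\sum_{j=1}^p\frac{t_j}{a-t_j}.
\end{equation}

Extending the work of Baik and Silverstein \cite{BaikS} on Johnstone's model \cite{J}, Bai and Yao \cite{BY} studied finitely many spikes $\al$ outside a general base spectrum, in terms of the limit $\psi$ of $\psi_n$. They found three behaviors. A \emph{distant} spike, for which $\psi'(\al)>0$, produces sample eigenvalues near $\psi(\al)$, with fluctuations of order $n^{-1/2}$. The eigenvalues produced by a \emph{close} spike, for which $\psi'(\al)\le0$, go to an edge if the population gap containing $\al$ survives in the sample spectrum, and to a quantile if this gap has closed. The three cases meet when $\psi'(\al)=\psi''(\al)=0$. The limiting density then has a cusp.

Fluctuations have since been found for one type of point at a time. At a regular edge the Tracy--Widom law holds \cite{EK,BPZ,LS,KY,FJ}; see \cite{CL} for a recent extension to dependent coordinates. For Gaussian data, critical spikes at the largest eigenvalue were treated in \cite{BBP,BV}. At a cusp, Hachem, Hardy and Najim \cite{HHN} obtained the Pearcey kernel for complex Gaussian data. To our knowledge, the cusp problem has remained open for real data, even Gaussian, and for non-Gaussian data. Cusp universality is known for Wigner-type and correlated Hermitian matrices \cite{EKS,CEKS,EHR}. These theorems assume a lower bound on the variances, which the linearization of $S_n$ does not satisfy, and a bounded solution of the Dyson equation, which rules out a spike at the cusp. Moreover, a general population has singular points that are neither regular edges nor cusps.

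The aim of this paper is to treat all such points by a single theorem. We blow up $\psi_n$ around a real point $\al_n$ at a scale $\de_n\to0$:
\begin{equation}\label{thetan}
\theta_n(v)=\frac{n\de_n}{\al_n}\Big\{\psi_n\big(\al_n(1+\de_nv)\big)-E_n\Big\}.
\end{equation}
The results are as follows.
\begin{itemize}
\item Along subsequences, every sequence of points $E_n$ in a compact subset of $(0,\infty)$ either lies in the bulk or admits a nondegenerate limit $\theta$ of \eqref{thetan}. This limit is a polynomial of degree at most three plus a regularized sum of simple poles, possibly infinite in number (Proposition~\ref{dich}).
\item In the second case, the variables $n\de_n\al_n^{-1}(\lambda_i-E_n)$, suitably labelled, converge jointly to a law that depends only on $\theta$ and on whether the data are real or complex (Theorem~\ref{main}). A Gaussian fourth moment is assumed only when $\de_n=n^{-1/2+o(1)}$. At every scale, the fourth moment is the only feature of the entries that can matter (Theorem~\ref{entries}).
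\item In particular, cusp universality holds for sample covariance matrices, and spikes in the closing gap produce a universal transition at the scale $n^{-3/4}$ (Theorem~\ref{cusp}).
\end{itemize}
We assume that the entries have moments of all orders. The bulk and the hard edge are not treated.

The main step is to compare two Gaussian populations. The expectation of a local statistic is a symmetric function of the population eigenvalues, and it is smooth in suitable coordinates. These two facts force its partial derivatives to be approximately the values of a single cubic polynomial. Hence the population eigenvalues far from $\al_n$ act only through four power sums. Using this repeatedly, we reduce the dimension from $n$ to a constant, with summable errors. Neither Dyson Brownian motion nor a formula for the eigenvalue density is needed.

Interpolation between populations was used at regular edges in \cite{LS,FJ}, where the necessary cancellations come from resolvent expansions. In the complex Gaussian case the role of $\theta$ is suggested by the contour integrals of \cite{BBP,BP}. To pass to general entries we use Lindeberg's replacement method, in the spirit of \cite{TV} and column by column as in \cite{PY}.

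The paper is arranged as follows. The model is specified in \S\ref{sec:model}, and \S\ref{sec:MP} concerns Mar\v cenko--Pastur distributions. The entries are compared in \S\ref{sec:entries}. The limit theorem is proved in \S\ref{sec:main} and applied to cusps in \S\ref{sec:cusp}. Three technical lemmas are deferred to \S\ref{sec:lemmas}.

\section{Population model and local profiles}\label{sec:model}

The letters $c,C$ denote positive constants, and $A\asymp B$ means $c\le A/B\le C$. The following assumptions are in force everywhere.
\begin{enumerate}
\item[(a)] The entries $w_{ij}$ of $W$ are i.i.d.\ with a fixed law having mean $0$, variance $1$ and finite moments of all orders. They are real ($\beta=1$), or complex with $\E w_{11}^2=0$ ($\beta=2$).
\item[(b)] $p\asymp n$.
\item[(c)] $T$ is nonrandom and Hermitian, real if $\beta=1$, and $c\le t_j\le C$ for all $j$.
\end{enumerate}
We put $\mu_4=\E|w_{11}|^4$; its Gaussian value is $1+2/\beta$. The eigenvectors of $T$ are arbitrary, and its spectral distribution need not converge. All points $E$, $E_n$ lie in a fixed compact subset of $(0,\infty)$.

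\begin{defi}
A \emph{profile} is a meromorphic function $\theta$ on $\CC$, real on $\R$, such that $\im\theta>0$ somewhere in the upper half-plane $\CC^+$ and
\begin{equation}\label{profile}
\theta'''(v)=-6\Big\{\kappa+\sum_j\frac1{(v-v_j)^4}\Big\}.
\end{equation}
Here $\kappa\ge0$, and $(v_j)$ is a finite or infinite family of nonzero reals, repetitions allowed, with $\sum_jv_j^{-4}<\infty$.

The population \emph{has profile $\theta$ at $(E_n,\al_n,\de_n)$} if $\al_n$ is real, $|\al_n|\asymp1$, $0<\de_n\to0$, and $\theta_n\to\theta$ locally uniformly in $\CC^+$.
\end{defi}

The condition $v_j\ne0$ only serves to fix the labels below. It can always be arranged, since replacing $\al_n$ by $\al_n(1+\de_nv_*)$ replaces $\theta$ by $\theta(\cdot+v_*)$.

Let $y_1\ge\dots\ge y_N$ be the eigenvalues of a Hermitian matrix, with $y_i=+\infty$ for $i<1$ and $y_i=-\infty$ for $i>N$. We call $(y_{\nu+i})_{i\in\Z}$ its spectrum \emph{labelled from $\nu$}. The object of study is the spectrum $x_n=(x_{n,i})$ of $n\de_n\al_n^{-1}(\underline S_n-E_n)$ labelled from $\nu_n=\#\{j:t_j/\al_n>1\}$. For $\al_n>0$,
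\[
x_{n,i}=\frac{n\de_n}{\al_n}\,(\lambda_{\nu_n+i}-E_n).
\]
Negative $\al_n$ occur at the lower edge when $p>n$. Convergence in law refers to the compact product space $[-\infty,\infty]^{\Z}$.

\section{Mar\v cenko--Pastur distributions and their singular points}\label{sec:MP}

\subsection{Known facts and the natural scale}
For $z\in\CC^+$ the equation
\begin{equation}\label{MP}
z=-\frac1m+\frac1n\tr(T^{-1}+m)^{-1}=\psi_n(-1/m)
\end{equation}
has a unique solution $m=m(z)$ in $\CC^+$. It is the Stieltjes transform of a probability measure $F_n$ on $[0,C]$ which has no atom in $(0,\infty)$ \cite{MP,SC}. Put $a(z)=-1/m(z)$. Direct computation gives
\begin{equation}\label{impsi}
\begin{gathered}
\frac{\im\psi_n(a)}{\im a}=1-\frac1n\sum_j\frac{t_j^2}{|a-t_j|^2},\\
\re\psi_n'(a)-\frac{\im\psi_n(a)}{\im a}=\frac2n\sum_j\frac{t_j^2(\im a)^2}{|a-t_j|^4}.
\end{gathered}
\end{equation}

\begin{lemma}\label{mfacts}
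Let $z=E+\ii\eta$ with $0<\eta\le1$, and let $d_i$ be the diagonal entries of $|T^{-1}+m|^{-2}$. Then
\[
|m|\asymp1,\qquad c\eta\le\im m\asymp\im a,\qquad c\le d_i\le(\im m)^{-2},\qquad \sum_id_i\asymp n.
\]
Moreover $\im a$ increases with $\eta$, $\im m/\eta$ decreases, and $|m'|\le\im m/\eta$.
\end{lemma}

\begin{proof}
The first identity in \eqref{impsi} gives $|m|^2\sum d_i\le n$. By \eqref{MP} and the Cauchy--Schwarz inequality, $|zm|\le1+\sqrt{p/n}$. If $|m|\le1/(2\|T\|)$, then \eqref{MP} gives $1/|m|\le C$. This proves $|m|\asymp1$ and the bounds on $d_i$. By \eqref{impsi}, $\re\psi_n'(a)>0$. Hence $\re a'(z)>0$, and $\im a$ increases. The other claims hold for any Stieltjes transform of a probability measure on $[0,C]$.
\end{proof}

The \emph{natural scale} $\eta(E)$ is the unique solution of $n\eta\im m(E+\ii\eta)=1$. With $m$ and $d_i$ evaluated at $E+\ii\eta(E)$, define
\[
\rho(E)=\im m=\frac1{n\eta(E)},\qquad \Lambda(E)=\rho(E)\Big(\frac1n\sum_id_i^2\Big)^{1/2}.
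\]
By Lemma~\ref{mfacts}, $\eta(E)\le Cn^{-1/2}$, $\rho(E)\ge cn^{-1/2}$ and $\Lambda(E)\le C$.

\subsection{Singular points}
Put $v_{n,j}=(t_j/\al_n-1)/\de_n$. Then
\begin{equation}\label{imtheta}
\frac{\im\theta_n(v)}{\im v}=n\de_n^2-\sum_j\frac{(t_j/\al_n)^2}{|v-v_{n,j}|^2},\qquad
\theta_n'''(v)=-6\sum_j\frac{(t_j/\al_n)^2}{(v-v_{n,j})^4}.
\end{equation}
Suppose for a moment that
\begin{equation}\label{l4}
\sum_j(1+v_{n,j}^4)^{-1}\le C.
\end{equation}
Along a subsequence, the $v_{n,j}$ that remain bounded converge, and their weights $(t_j/\al_n)^2$ tend to $1$. On a compact set, the terms with $|v_{n,j}|>R$ in the last sum add up to a nonnegative constant plus $O(1/R)$. So along a further subsequence, $\theta_n'''$ converges to a function of the form \eqref{profile}, possibly with a pole at $0$. The convergence is locally uniform off the poles.

\begin{lemma}\label{scales}
Suppose that the population has profile $\theta$. Then \eqref{l4} holds, $cn^{-1/2}\le\de_n\le Cn^{-1/4}$, and $\theta_n\to\theta$ locally uniformly off the poles of $\theta$. For fixed real $x$ and $E=E_n+\al_nx/(n\de_n)$,
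\[
\eta(E)\asymp(n\de_n)^{-1},\qquad\rho(E)\asymp\de_n,\qquad\Lambda(E)\le C(n\de_n^2)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Subtracting the first identity in \eqref{imtheta} at $v=\ii$ and at $v=2\ii$ gives \eqref{l4}. Since $|v_{n,j}|\le C/\de_n$, we get $n\de_n^4\le C$. Convergence off the poles follows by integrating $\theta_n'''$. Fix $v_0\in\CC^+$ with $\im\theta(v_0)>0$. Then \eqref{imtheta} gives $n\de_n^2\ge c$.

By uniqueness in \eqref{MP}, the rescaled function $a(z)$ is an inverse of $\theta_n$ which maps $\CC^+$ into itself and sends $\theta_n(v_0)$ to $v_0$. (If $\al_n<0$, use $a(\bar z)=\overline{a(z)}$.) By the Schwarz--Pick lemma it maps compact subsets of $\CC^+$ into compact subsets, uniformly in $n$. Thus $n\eta\im m(E+\ii\eta)\asymp1$ at $\eta=(n\de_n)^{-1}$. Since $\im a$ increases with $\eta$, the estimates for $\eta(E)$ and $\rho(E)$ follow. Finally, by \eqref{l4},
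\[
\Lambda(E)^2\le\frac{\rho(E)^2}n\tr|T^{-1}+m|^{-4}\le\frac C{n\de_n^2}.\qedhere
\]
\end{proof}

We say that $(E_n)$ is \emph{in the bulk} if the measures $B\mapsto nF_n(E_n+\eta(E_n)B)$ converge vaguely to $dx/\pi$. This means that $F_n$ is asymptotically flat on the scale of the eigenvalue spacing.

\begin{prop}\label{dich}
Every sequence $(T_p,E_n)$ has a subsequence along which either $(E_n)$ is in the bulk, or the population has a profile at some $(E_n,\al_n,\de_n)$.
\end{prop}

\begin{proof}
Write $\eta=\eta(E_n)$, $\rho=\rho(E_n)$ and $z=E_n+\ii\eta$. The function $s_n(x)=\{m(E_n+\eta x)-\re m(z)\}/\rho$ is an injective holomorphic self-map of $\CC^+$ fixing $\ii$. Its imaginary part is $\pi$ times the Poisson integral of the rescaled measure. If $s_n'(\ii)\to0$, Hurwitz's theorem gives $s_n\to\ii$, so $(E_n)$ is in the bulk.

Otherwise $|\psi_n'(a)|\le C\eta/\rho=C/(n\rho^2)$ along a subsequence, where $a=a(z)$. By \eqref{impsi}, $\sum_j(\im a)^4|a-t_j|^{-4}\le C$. Hence $\im a\le Cn^{-1/4}$, and \eqref{l4} holds with $\al_n=\re a$ and $\de_n=\im a/|\al_n|$. Also $\theta_n(\ii)\to\ii$, and $\theta_n'(\ii)$ is bounded. Pass to a subsequence along which $\theta_n'''$ converges, and take a real $v_*$ that is not a pole of the limit. By Taylor's formula at $v_*$, $\theta_n$ is a convergent sequence plus a quadratic polynomial with real coefficients. The value and derivative of this polynomial at $\ii$ are bounded, so its coefficients are bounded. Extract a convergent subsequence and replace $\al_n$ by $\al_n(1+\de_nv_*)$.
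\end{proof}

\section{Influence of the distribution of the entries}\label{sec:entries}

\begin{thm}\label{entries}
Let $W,W'$ satisfy \textup{(a)} with the same $\beta$ and with fourth moments $\mu_4,\mu_4'$. Let $\lambda_i,\lambda_i'$ be the sample eigenvalues for the same $T$. There is an absolute constant $C_1$ such that, for fixed $k$ and $\ep>0$ and all large $n$,
\begin{multline*}
\PP\big(\lambda_{i_b}\le E_b-n^{-\ep}\eta(E_b),\ b\le k\big)\le
\PP\big(\lambda'_{i_b}\le E_b+n^{-\ep}\eta(E_b),\ b\le k\big)\\
+n^{C_1\ep}\max_{b\le k}\big\{\rho(E_b)+|\mu_4-\mu_4'|\Lambda(E_b)\big\},
\end{multline*}
uniformly in the indices $i_b$ and the points $E_b$.
\end{thm}

For $z\in\CC^+$, let $\sC_z(x)=1+\pi^{-1}\arg(x-z)$, with the argument in $(-\pi,0)$. This is a Cauchy distribution function. Let $\chi_q$ be the distribution function whose density is proportional to $\prod_{s=1}^q(x^2+s^2)^{-1}$. Its tails are $O(|x|^{1-2q})$, and by partial fractions $\chi_q=\sum_{s\le q}c_s\sC_{\ii s}$ with real $c_s$.

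\begin{proof}
Put $K=n^\ep$. Exponents of $K$ denoted by $C$ are absolute, and $C_1$ is chosen larger than all of them. We may assume $\rho(E_b)\le K^{-C_1}$ for all $b$. In Steps 1 and 2 we drop the index $b$, and $\eta,\rho,m,d_i$ refer to the natural scale at $E$.

\emph{Step 1: smoothing.} By Sylvester's law of inertia, the number $N(E)$ of $\lambda_i>E$ is the number of positive eigenvalues of
\[
A=(nE)^{-1}WW^*-T^{-1}.
\]
Let $\eta_0=K^{-3}\eta$ and $Y=\tr\chi_q(A/\eta_0)$, with $q$ so large that $pK^{1-2q}\to0$. Since $I\le\|T\|T^{-1}$, comparing the inertia of $A\pm K\eta_0$ gives the deterministic bounds
\[
N(E+\eta/K)-o(1)\le Y\le N(E-\eta/K)+o(1).
\]
Let $\varphi$ be a product of $k$ smooth decreasing functions, the $b$-th falling from $1$ to $0$ on $[i_b-\frac23,i_b-\frac13]$. It suffices to compare the expectations of $\varphi(Y_1,\dots,Y_k)$ under $W$ and $W'$. We replace the columns one at a time.

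\emph{Step 2: the resolvent without one column.} Let $A^\circ$ be formed from the $n-1$ columns that are not being replaced. Put $G_s=(A^\circ-\ii s\eta_0)^{-1}$ and $\Pi=-(T^{-1}+m)^{-1}$. We claim that, with probability at least $1-n^{-3}$,
\begin{equation}\label{entry}
|(G_s-\Pi)_{ij}|\le K^C\rho\sqrt{d_id_j}\qquad\text{for all }i,j\text{ and }s\le q.
\end{equation}
Let $m_1=m(E+\ii K\eta)$. Lemma~\ref{mfacts} gives $c\rho\le\im m_1\le K\rho$ and $|m_1-m|\le K\rho$. Hence $|x+m|\le CK|x+m_1|$ for real $x$. So $M=-(T^{-1}+m_1)^{-1}$ satisfies \eqref{entry} in place of $G_s$, and $\im M_{ii}\le K^C\rho d_i$.

Apply Lemma~\ref{local} with $B=-T^{-1}$, $\tau_l=1/(nE)$ and $\omega_0=m_1$. By \eqref{MP},
\[
\sigma_l=-\frac{m_1}{n(1+\ii K\eta m_1)},\qquad
\omega_{n-1}=\frac{\ii K\eta m_1^2}{1+\ii K\eta m_1}+O(1/n).
\]
As $\im m_1$ is small and $1/n=\rho\eta$, we have $|\omega_{n-1}|\asymp\im\omega_{n-1}\asymp K\eta$. Also $\im\tr M\ge cn\rho$, so the lemma applies. Moving from $\omega_{n-1}$ to $\ii s\eta_0$ by \eqref{move} proves \eqref{entry}.

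Note that $|\Pi_{ij}|\le\min(\sqrt{d_i},\sqrt{d_j})$, $\im\Pi_{ii}=\rho d_i$ and $\rho\sqrt{d_i}\le1$. Put $B_s=G_s/n$ and $\Delta_s=E+\tr B_s$. Then \eqref{entry} and \eqref{MP} give
\begin{equation}\label{Bbounds}
\begin{gathered}
\Delta_s=-1/m+O(K^C\rho),\qquad\|B_s\|_F\le K^C\rho,\\
|(B_s)_{ij}|\le\frac{K^C}n\min(\sqrt{d_i},\sqrt{d_j}),\qquad
\Big|\im\frac{(B_s)_{ii}}{\Delta_s}\Big|\le\frac{K^C\rho d_i}n.
\end{gathered}
\end{equation}

\emph{Step 3: one replacement.} Condition on the other columns, assuming \eqref{entry} for every $b$. Let $w$ be the remaining column and $Z_s=w^*B_sw-\tr B_s$. By the rank one determinant formula, for small $Z_s$,
\[
Y=Y^\circ+\frac1\pi\sum_sc_s\im\log(1+Z_s/\Delta_s),
\]
where $Y^\circ$ does not depend on $w$. From now on $\rho$ and $\Lambda$ denote maxima over $b$. Expand $\varphi(Y_1,\dots,Y_k)$ in the real and imaginary parts of all the $Z$'s, to a fixed order $\ell-1$. Since $\varphi$ is bounded, the remainder is $O(|Z|^\ell)$ for all values of $Z$. By \eqref{qf} its expectation is $O((K^C\rho)^\ell)$, which is $O(n^{-3})$ for large $\ell$.

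The terms of degree at most one have the same expectation for the two laws. By Lemma~\ref{graph} and \eqref{Bbounds}, the expectations of terms of degree at least three differ by at most $K^C\rho/n$.

The terms of degree two are bounded multiples of $\im(Z/\Delta)\im(\tilde Z/\tilde\Delta)$ and of $\im\{(Z/\Delta)^2\}$. When the law changes, the expected product of two centered forms with matrices $B,\tilde B$ changes by $(\mu_4-\mu_4')\sum_iB_{ii}\tilde B_{ii}$. By \eqref{Bbounds}, the vector $(B_{ii}/\Delta)_i$ has norm at most $K^Cn^{-1/2}$, and its imaginary part has norm at most $K^C\Lambda n^{-1/2}$. So these terms differ by at most $K^C|\mu_4-\mu_4'|\Lambda/n$. Summing over the $n$ columns completes the proof.
\end{proof}

\section{Limit laws at singular points}\label{sec:main}

Let $H_M$ be an $M\times M$ GOE ($\beta=1$) or GUE ($\beta=2$) matrix whose off-diagonal entries have variance $1$.

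\begin{thm}\label{main}
For each profile $\theta$ and each $\beta\in\{1,2\}$ there is a random nonincreasing sequence $X^\theta=(X_i)_{i\in\Z}$ in $[-\infty,\infty]$, with $X_i\to\mp\infty$ almost surely as $i\to\pm\infty$, that has the following properties.
\begin{enumerate}
\item[(i)] Assume \textup{(a)--(c)}, and suppose that the population has profile $\theta$ at $(E_n,\al_n,\de_n)$. If $\de_n\ge n^{-1/2+c}$ for some $c>0$, or if $\mu_4=1+2/\beta$, then $x_n$ converges in law to $X^\theta$.
\item[(ii)] Consider a sequence of matrices $e+b\diag(v_1,\dots,v_M)+\sqrt b\,H_M$, in which $M$, $b>0$ and the real numbers $e,v_j$ may all vary. Suppose that
\[
e+bv+\sum_{j\le M}\frac1{v-v_j}\longrightarrow\theta(v)
\]
locally uniformly in $\CC^+$. Then their spectra, labelled from $\#\{j:v_j>0\}$, converge in law to $X^\theta$.
\end{enumerate}
\end{thm}

\subsection{Gaussian configurations}
It is convenient to enlarge the model. A \emph{configuration} $\fc$ consists of a scale $\de>0$, a dimension $N$, a real shift $D$, and finitely many real numbers $\xi_j$, called \emph{rows}. Its matrix is
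\[
\cA=\de\sum_jt_jw_jw_j^*-D,\qquad t_j=\frac{\xi_j}{\de+\xi_j},
\]
where the $w_j$ are independent standard Gaussian vectors in $\R^N$ or $\CC^N$. The spectrum is labelled from $\nu=\#\{j:1<t_j<\infty\}$.

Negative $t_j$ are allowed. A row with $\xi_j=-\de$ is called \emph{infinite}. Its term is omitted from the sum, and $\cA$ is compressed to $w_j^\perp$. By rotation invariance, this has the same effect in law as deleting the row and lowering $N$ by one. Rows with $\xi_j=0$ have no effect. Define
\[
\Theta(\zeta)=\frac{N\de}{1-\de\zeta}+\sum_j\frac{\xi_j}{1+\xi_j\zeta}-D,\qquad
P_k=\sum_j\xi_j^k-N(-\de)^k-D\mathbf 1_{\{k=1\}}.
\]
These are also unchanged when an infinite row is deleted and $N$ is lowered. They are related by
\begin{equation}\label{expand}
\Theta(\zeta)=P_1-P_2\zeta+P_3\zeta^2-P_4\zeta^3
+\zeta^4\Big\{\sum_j\frac{\xi_j^5}{1+\xi_j\zeta}+\frac{N\de^5}{1-\de\zeta}\Big\}.
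\end{equation}

\begin{prop}\label{gauss}
Let $\fc_n$ be configurations with scales $\de_n\to0$ and at most $C\de_n^{-4}$ rows, such that $|t_j|\le C$ and $\sum\xi_j^4+N\de_n^4\le C$. Suppose that $\Theta_n$ converges to a profile $\theta$, locally uniformly off its poles. Then the labelled spectra converge in law to a sequence $X^\theta$ whose law depends only on $\beta$ and $\theta$, and $X_i\to\mp\infty$ as $i\to\pm\infty$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main} from Proposition~\ref{gauss}]
(i) By Theorem~\ref{entries} and Lemma~\ref{scales} we may take $W$ Gaussian, and then $T$ diagonal. Divide $T$ and $E_n$ by $\al_n$. The matrix $n\de_n(\underline S_n-E_n)$ is that of the configuration
\[
N=n,\qquad D=n\de_nE_n,\qquad\xi_j=\frac{\de_nt_j}{1-t_j}=-\frac{t_j}{v_{n,j}},
\]
and $\Theta_n(\zeta)=\theta_n(\zeta/(1-\de_n\zeta))$. Since $0$ is not a pole of $\theta$, the $v_{n,j}$ stay away from $0$. The hypotheses of the proposition now follow from Lemma~\ref{scales}.

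(ii) As in Lemma~\ref{scales}, $\sum v_j^{-4}$ is eventually bounded and the convergence holds off the poles of $\theta$. Fix one matrix of the sequence. Consider the configuration with $M$ rows given by $t_j=1+\de v_j$, with $N=\lfloor b/\de^2\rfloor$ and $D=N\de-e$, and let $\de\to0$. Then $\Theta(\zeta)\to e+b\zeta+\sum_j(\zeta-v_j)^{-1}$. By the classical central limit theorem for the Gram matrix of $w_1,\dots,w_M$, the $M$ largest eigenvalues of $\cA$ converge in law to those of the given matrix. The others equal $-D$, which tends to $-\infty$. Choose $\de$ sufficiently small for each term of the sequence and apply the proposition.
\end{proof}

\subsection{Only four power sums matter}
We use test functions
\begin{equation}\label{class}
f=\sum_sc_s\sC_{z_s}\qquad\text{with}\qquad\sum_sc_s\im z_s=0,
\end{equation}
where the sum is finite and the $c_s$ are real. Examples are $\chi=\chi_2=2\sC_\ii-\sC_{2\ii}$, its translates and dilates, and $f_0=\sC_{-1+\ii}-\sC_{1+\ii}$, which satisfies $f_0(x)\asymp(1+x^2)^{-1}$. Put
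\[
Y_f=\tr f(\cA)-f(+\infty)\nu,\qquad\Phi(\fc)=\E\,\varphi(Y_{f_1},\dots,Y_{f_k}),
\]
where $\varphi$ has bounded $C^5$ norm. When $\xi_j$ crosses $-\de$, one eigenvalue passes between $+\infty$ and $-\infty$, and the change of $\nu$ compensates for it. Thus $Y_f$ is continuous there.

Fix a closed disc $U\subset\CC^+$ and $c_0>0$ with $\im\theta\ge3c_0$ on $U$, and fix a large constant $C_0$. A configuration is \emph{admissible} if
\begin{itemize}
\item $\sup_U|\Theta-\theta|\le c_0$ and $\sum\xi_j^4+N\de^4\le C_0$;
\item it has at most $C_0\de^{-4}$ rows;
\item after deletion of the infinite rows, its dimension is at least $1/\de$, and all rows but at most one satisfy $|t_j|\le C_0$.
\end{itemize}
Put $h=\de^{4/5}$. Let $\gamma>0$ be the absolute constant of Lemma~\ref{smooth}, and assume $|z_s|\le\de^{-4\gamma}$ for all nodes $z_s$. The constants below may depend on $\theta$, $C_0$, $k$, the $c_s$, the $\im z_s$ and the $C^5$ norm of $\varphi$, but not on the $\re z_s$.

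\begin{prop}\label{variation}
Consider a piecewise $C^1$ path of admissible configurations with fixed $N$ and small $\de$. Suppose that only rows with $|\xi_j|\le C_0h$ move, and that $\de$ varies only while all $|t_j|\le C_0$. Then
\begin{equation}\label{dPhi}
|d\Phi|\le C\de^{-1/20}\Big\{\sum_{k=1}^4|dP_k|+\sum_j\xi_j^4\,|d\xi_j|+|d\de|\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Fix a configuration on the path and put $A=\de^{-1/20}$.

\emph{Rows.} We show that there is a cubic polynomial $Q$, with coefficients $O(A)$, such that
\begin{equation}\label{cubic}
\partial_{\xi_j}\Phi=Q(\xi_j)+O(A\xi_j^4)\qquad\text{whenever }|\xi_j|\le C_0h.
\end{equation}
Add four rows $y_1,\dots,y_4$ near $0$, and write $y_5=\xi_j$. The function $\Phi$ is symmetric in $y_1,\dots,y_5$. By Lemma~\ref{smooth}, its $C^5$ norm on the cube $[-C_0h,C_0h]^5$ is $O(A)$.

Let $y^{(l)}$ be $y$ with coordinates $l$ and $l+1$ exchanged. For a function $g$ on the cube, set
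\[
(\nabla_lg)(y)=\frac{g(y)-g(y^{(l)})}{y_l-y_{l+1}}
=\int_0^1(\partial_l-\partial_{l+1})g\big(sy+(1-s)y^{(l)}\big)\,ds.
\]
This operator is bounded from $C^r$ to $C^{r-1}$, with a norm independent of the size of the cube. By symmetry, $\nabla_{l-1}\cdots\nabla_1\partial_1\Phi$ is the divided difference of the values $\partial_1\Phi,\dots,\partial_l\Phi$ at the nodes $y_1,\dots,y_l$. These divided differences are therefore $O(A)$ for $l\le5$.

For distinct $y_1,\dots,y_4$, let $Q_y$ be the cubic polynomial taking the value $\partial_l\Phi$ at $y_l$, $l\le4$. Here all the original rows are kept at their given values, so $Q_y$ does not depend on the choice of $j$. Newton's interpolation formula shows that its coefficients are $O(A)$ and that
\[
|\partial_{\xi_j}\Phi-Q_y(\xi_j)|\le CA\prod_{l\le4}|\xi_j-y_l|.
\]
Letting $y_1,\dots,y_4\to0$ along a suitable sequence gives \eqref{cubic}.

\emph{Shift.} For a row at $0$, the derivative of $\cA$ is $ww^*$, with $w$ independent of $\cA$. Since $\E ww^*=I$,
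\begin{equation}\label{dD}
\partial_D\Phi=-Q(0).
\end{equation}

\emph{Scale.} Suppose that all $t_j$ are bounded. Raise the dimension to $N+1$ and add a row $\xi_0=-\de$. This changes neither $\Phi$ nor $Q$. Now vary $r=1/(\de t_0)=1/\xi_0+1/\de$ near $0$. For $j\ne0$, let $b_j$ be the component of the $j$-th vector along $w_0$, and write again $w_j$ for its projection on $w_0^\perp$. Let $\cA$ be the compression to $w_0^\perp$. By Schur's formula, the determinant of the enlarged matrix minus $z$ is
\[
\det(\cA-z)\Big\{\frac{|w_0|^2}r+e-z-u^*(\cA-z)^{-1}u\Big\},\qquad u=\de\sum_{j\ne0}t_j\bar b_jw_j,
\]
where $e$ is real and does not depend on $r$. By the constraint in \eqref{class}, $\partial_rY_f$ at $r=0$ equals the derivative of $\tr f(\cA)$ in the direction $-uu^*/|w_0|^2$.

The $b_j$ are standard Gaussian, and $(b_j)$, $|w_0|$ and the projected vectors are independent. Averaging $uu^*$ over the $b_j$ gives $\de^2\sum t_j^2w_jw_j^*=\de^2\partial_\de\cA$. Also $\E|w_0|^{-2}=(N+1-2/\beta)^{-1}$ and $dr/d\xi_0=-\de^{-2}$. Using \eqref{cubic} and $N\de^4\le C_0$, we obtain
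\begin{equation}\label{ddelta}
\partial_\de\Phi=(N+1-2/\beta)\,\partial_{\xi_0}\Phi=NQ(-\de)+O(A).
\end{equation}

Finally, if $Q(\xi)=\sum_{k=1}^4q_k\xi^{k-1}$, then
\[
\sum_jQ(\xi_j)\,d\xi_j+NQ(-\de)\,d\de-Q(0)\,dD=\sum_{k=1}^4\frac{q_k}k\,dP_k.
\]
Together with \eqref{cubic}--\eqref{ddelta}, this proves \eqref{dPhi}.
\end{proof}

\subsection{Proof of Proposition~\ref{gauss}}
Let $P_k^{(n)}$ be the quantities $P_k$ of $\fc_n$. For $k\le4$ they are Taylor coefficients of $\Theta_n$ at $0$, up to sign, so they converge. The rows that do not tend to $0$ converge to the numbers $-1/v_j$, since each row gives a pole of $\Theta_n$ with residue $1$. The bound $\im\Theta_n\le CN\de_n^2$ on $U$ shows that $N\ge c\de_n^{-2}$. Thus $\fc_n$ is admissible for large $n$.

Fix a small $\de_*$. We shall deform $\fc_n$ into a configuration of scale $\de_*$ and bounded dimension.

\emph{Step 1: standard configurations.} Let $\de_n\le\de\le\de_*$, and call a row of $\fc_n$ \emph{large at scale $\de$} if $|\xi_j|>h=\de^{4/5}$. We construct a configuration of scale $\de$ which contains these large rows and satisfies
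\begin{equation}\label{target}
P_k=P_k^{(n)}\quad(k\le3),\qquad P_4=P_4^{(n)}+\de^{1/10}.
\end{equation}
With these target values, put $R_k=P_k-\sum_{\rm large}\xi_j^k$. Then $|R_2|\le Ch^{-2}$, $|R_3|\le Ch^{-1}$ and $R_4\le C$. Summing over the other rows of $\fc_n$ gives
\[
R_4-\de^{1/10}+2\de_nR_3+\de_n^2R_2=\sum_{|\xi_j|\le h}\xi_j^2(\xi_j+\de_n)^2\ge0.
\]
Consequently
\begin{equation}\label{R}
\de^2|R_2|+\de|R_3|\le C\de^{1/5},\qquad\tfrac12\de^{1/10}\le R_4\le C.
\end{equation}

Take as dimension any multiple $N$ of $8$ with $|R_4/(N\de^4)-\frac98|\le c_1$, where $c_1$ is a small absolute constant. To the large rows add $N/8$ rows equal to $\de u_1$, $N$ rows equal to $\de u_2$, and $N$ rows equal to $\de u_3$. For $k=2,3,4$, condition \eqref{target} reads
\begin{equation}\label{system}
\tfrac18u_1^k+u_2^k+u_3^k-(-1)^k=\frac{R_k}{N\de^k}.
\end{equation}
At $u=(-2,\frac12,-\frac12)$ the left sides are $(0,0,\frac98)$, and their Jacobian is a nonzero multiple of a Vandermonde determinant. By \eqref{R} and the inverse function theorem, \eqref{system} has a unique solution near this point. Choose $D$ to give the required $P_1$. We call the result a \emph{standard configuration of scale $\de$}. Its $t_j$ are bounded, and $\de^{-3}\le N\le C\de^{-4}$.

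All configurations used in Steps 2 and 3 contain the large rows, have their other rows of size $O(h)$, and satisfy $N\de^4\le C$ and $P_k=P_k^{(n)}+O(\de^{1/10})$ for $k\le4$. It follows that
\begin{equation}\label{sums}
\sum\xi_j^4\le C,\qquad\sum\xi_j^2\le C\de^{-2}.
\end{equation}
By \eqref{expand}, also $|\Theta-\Theta_n|\le C\de^{1/10}$ on $U$. So the first condition of admissibility holds if $\de_*$ is small and $n$ is large.

\emph{Step 2: exchanging rows at a fixed scale.} Let $\fc,\fc'$ be two such admissible configurations of the same scale $\de$, with bounded $t_j$. Suppose that they have the same rows outside $[-h,h]$ and the same $P_1,P_2,P_3$, and that $|P_4-P_4'|\le\de^{1/10}$. We claim that
\begin{equation}\label{exchange}
|\Phi(\fc)-\Phi(\fc')|\le C\de^{1/20}.
\end{equation}

Add infinite rows to the configuration of smaller dimension, so that the dimensions agree. A \emph{move} either takes one row of $\fc$ in $[-h,h]$ linearly to $0$, or grows one such row of $\fc'$ linearly from $0$. Each move lasts one unit of time. The move of a row $\xi$ changes $(P_2/h^2,P_3/h^3,P_4/h^4)$ by the vector
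\[
\pm(\xi^2/h^2,\ \xi^3/h^3,\ \xi^4/h^4),
\]
which has norm at most $\sqrt3$.

The Steinitz lemma \cite{GS} states that vectors of norm at most $1$ in $\R^d$ with sum zero can be ordered so that all partial sums have norm at most $d$. Apply it to the vectors above minus their mean, and perform the moves in the resulting order. Then $(P_k/h^k)_{k=2,3,4}$ stays at bounded distance from the linear interpolation of its initial and final values. By \eqref{sums}, the difference between the two has total variation at most $C\de^{-2}h^{-2}$.

We cancel this difference with three extra rows $Lhy_1,Lhy_2,Lhy_3$, where $L$ is a large absolute constant and $y$ is near $(1,2,3)$. The power sums of $y$ of orders $2,3,4$ are local coordinates there, and they need only be changed by $O(L^{-2})$. So we can choose $y$, as a function of time, so that $P_2$ and $P_3$ are constant and $P_4$ is linear. The path of $y$ starts and ends at $(1,2,3)$ and has length at most $C\de^{-2}h^{-2}$. The three rows are grown from $0$ before the first move and returned to $0$ after the last, which changes $P_2,P_3,P_4$ by $O(h^2)$. At all times $D$ is adjusted to keep $P_1$ constant.

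The path is admissible. Indeed, only the row being moved can have a large finite $t_j$, and deleting the infinite rows always leaves a dimension of at least $\min(N,N')-1$. Integrating \eqref{dPhi} bounds the left side of \eqref{exchange} by
\[
C\de^{-1/20}\big\{\de^{1/10}+h^2+h+h^5\de^{-2}h^{-2}\big\}.
\]
The term $h$ accounts for the moved rows, and the last term, equal to $\de^{2/5}$, for the three extra ones. This proves \eqref{exchange}.

\emph{Step 3: increasing the scale.} By \eqref{exchange}, we can pass from $\fc_n$ to a standard configuration of scale $\de_n$.

Next, start from a standard configuration of scale $\de$ and raise the scale continuously to $\de'\le(1+c_1)\de$. Keep $N$, the large rows and $P_1,\dots,P_4$ fixed, by solving \eqref{system} and adjusting $D$. This is possible if $c_1$ is small. Each moving row has size $O(\de)$ and travels a distance $O(\de)$. By \eqref{dPhi}, $\Phi$ changes by at most $C\de^{19/20}$. Then \eqref{exchange} leads to any standard configuration of scale $\de'$.

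Iterate along scales that increase geometrically up to $\de_*$. The errors sum to at most $C\de_*^{1/20}$. Choose $\de_*$ so that $\de_*^{4/5}\ne1/|v_j|$ for all $j$. At scale $\de_*$, the large rows and the $R_k$ then converge as $n\to\infty$. We may therefore take the final dimension independent of $n$, and the final configurations converge to a configuration $\fc^*$ determined by $\theta$ and $\de_*$. By continuity in fixed dimension,
\begin{equation}\label{reduce}
\limsup_n|\Phi(\fc_n)-\Phi(\fc^*)|\le C\de_*^{1/20},
\end{equation}
provided $|z_s|\le\de_*^{-4\gamma}$. Letting $\de_*\to0$ shows that $\Phi(\fc_n)$ converges, and that the limit is the same for all sequences with profile $\theta$.

\emph{Step 4: removing the smoothing.} In $\fc^*$, each $Y_f$ is bounded by a constant. Apply \eqref{reduce} with a smooth cutoff $\varphi$ placed beyond this constant; its $C^5$ norm does not depend on where it is placed. Letting $\de_*\to0$, we see that $Y_f(\fc_n)$ is tight for every $f$. In particular $V_n=\tr f_0(\cA_n)$ is tight.

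Let $\cN_n(x)$ be the number of eigenvalues of $\cA_n$ above $x$, minus $\nu$. Take $f=\chi((\cdot-x)/\eta)$ with $0<\eta\le1$. The tails of $\chi$ are cubic, so
\begin{equation}\label{sandwich}
\cN_n(x+\sqrt\eta)-C_x\eta^{3/2}V_n\le Y_f\le\cN_n(x-\sqrt\eta)+C_x\eta^{3/2}V_n.
\end{equation}
The eigenvalue with label $i$ is at most $x$ exactly when $\cN_n(x)\le i-1$. Choose $\varphi$ as in Step 1 of the proof of Theorem~\ref{entries}. For any two subsequential limits $X,X'$, possibly arising from different sequences with profile $\theta$, we get
\[
\PP(X_{i_b}\le x_b-2\sqrt\eta,\ b\le k)\le\PP(X'_{i_b}\le x_b+2\sqrt\eta,\ b\le k)+o(1)
\]
as $\eta\to0$. By symmetry, $X$ and $X'$ have the same law, which proves the convergence. Finally, \eqref{sandwich} shows that $\cN_n(x)$ is tight for each $x$. Hence $X_i\to\mp\infty$ as $i\to\pm\infty$. \qed

\subsection{Case of distant spikes and regular edges}
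The classical regimes correspond to the simplest profiles, which we give up to a translation of $v$.

A distant spike $\al$ of multiplicity $r$ has $\de_n=n^{-1/2}$ and $\theta(v)=\psi'(\al)v+r/v$. By part (ii) of Theorem~\ref{main}, the finite terms of $X^\theta$ are the eigenvalues of $\sqrt{\psi'(\al)}\,H_r$. This is the central limit theorem for distant spikes when the fourth moment is Gaussian. The limit in \cite{BY} depends in general on $\mu_4$, so the condition in part (i) cannot simply be dropped.

A regular upper edge has $\de_n\asymp n^{-1/3}$ and $\theta(v)=v^2$. Critical spikes at that edge give $\theta(v)=v^2+\sum_{k\le r}(v-v_k)^{-1}$. These profiles occur in Johnstone's model with Gaussian data, so $X^\theta$ is given by the Tracy--Widom laws and their deformations \cite{BBP,BV}. Theorem~\ref{main} transfers these laws to every population with the same profile, including at inner edges.

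\section{Spikes in a closing gap}\label{sec:cusp}

Suppose that $r\ge0$ eigenvalues $\al_{n,1},\dots,\al_{n,r}$ of $T$ tend to a point $\al>0$. The other eigenvalues, called base eigenvalues, are assumed to stay away from $\al$. Let $\psi_n^0$ be the function \eqref{psi} formed from the base eigenvalues. Assume that $p/n\to y$ and that the spectral distribution of $T$ tends to $H$. Then, near $\al$,
\[
\psi_n^0(a)\to\psi(a)=a+ya\int\frac t{a-t}\,dH(t).
\]
We consider the cusp condition $\psi'(\al)=\psi''(\al)=0$. Since $\psi'''(\al)<0$, the function $(\psi_n^0)''$ has a zero $\al_n\to\al$. Put
\[
E_n=\psi_n^0(\al_n),\qquad\sigma=\big(-\al^2\psi'''(\al)/6\big)^{1/4},
\]
and let $\nu_n^0$ be the number of base eigenvalues above $\al$.

\begin{thm}\label{cusp}
Assume \textup{(a)--(c)}, and suppose that
\[
\sigma^{-2}\sqrt n\,(\psi_n^0)'(\al_n)\to\tau\in\R,\qquad
\sigma n^{1/4}\Big(\frac{\al_{n,k}}{\al_n}-1\Big)\to v_k\in\R\quad(k\le r).
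\]
Then the variables
\[
\frac{n^{3/4}}{\sigma\al}\,\big(\lambda_{\nu_n^0+i}-E_n\big),\qquad i\in\Z,
\]
converge jointly in law to finite random variables whose law depends only on $\beta,\tau,v_1,\dots,v_r$. This law is also the limit, as $M\to\infty$, of the spectrum labelled from $M$ of
\begin{equation}\label{BH}
b\diag(VI_M,\,v_1,\dots,v_r,\,-VI_M)+\sqrt b\,H_{2M+r},
\end{equation}
where $V=(2M)^{1/4}$ and $b=V^2+\tau$.
\end{thm}

For $r=0$, \eqref{BH} is the critical Gaussian matrix with a symmetric external source. Its limit is the Pearcey process \cite{BH,TW} when $\beta=2$, and the real cusp statistics of \cite{CEKS} when $\beta=1$. For $r\ge1$ and $\beta=2$ it is a Pearcey model with inliers, as considered in \cite{ADMV}. The labels $i=1,\dots,r$ are the ranks of the spikes, so they give the sample eigenvalues that \cite{BY} associates with them.

\begin{proof}
Since $\psi'(\al)=0$, we have $\psi(\al)=y\al^2\int t(\al-t)^{-2}dH(t)>0$. Take $\de_n=1/(\sigma n^{1/4})$. Taylor's formula gives
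\[
\theta_n(v)\to\theta(v)=\tau v-v^3+\sum_{k\le r}\frac1{v-v_k}.
\]
The function attached to \eqref{BH} is $bv-2Mv/(V^2-v^2)+\sum_k(v-v_k)^{-1}$, which has the same limit. Clearly $\im\theta(\ii s)>0$ for large $s$. Translate $v$ by some $v_*$ larger than all the $v_k$ and apply both parts of Theorem~\ref{main}. This gives the convergence.

It remains to show that the limits are finite. By interlacing in \eqref{BH}, we may assume $r=0$. Since $\cN_n(0)$ is tight, it suffices to show that the number of points in $[0,x]$, and in $[-x,0]$, tends to infinity in probability as $n\to\infty$ and then $x\to\infty$. We treat $[0,x]$; the other case is symmetric.

Let $\de_*\to0$ and $R=\de_*^{-\gamma}$. In $\fc^*$, take $\zeta=Re^{\ii\phi}$ with fixed $\phi\in(\pi/3,2\pi/3)$. By \eqref{expand}, $z=\Theta(\zeta)=(1+o(1))R^3e^{\ii(3\phi-\pi)}$. By \eqref{conflaw} below, the eigenvalues $y_i$ satisfy
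\[
\sum_i\frac{\im z}{|y_i-z|^2}=(1+o(1))R\sin\phi
\]
with probability tending to one. The choice $\phi=\pi/2$ gives $\sum_i(y_i^2+R^6)^{-1}\le CR^{-2}$. Now take $\phi=\pi/3+\ep$ with a small fixed $\ep$. The eigenvalues outside $[R^3/2,2R^3]$ contribute at most $C\ep R$ to the sum, and each one inside contributes at most $C/(\ep R^3)$. So this interval contains at least $cR^4$ eigenvalues.

The function $f=\chi(\cdot-R^3/4)-\chi(\cdot-3R^3)$ takes values in $[0,1]$. It exceeds $1/2$ on that interval and is at most $Cf_0$ outside $[0,4R^3]$. By \eqref{reduce}, $Y_f(\fc_n)\ge cR^4$ with probability close to one. Hence $[0,4R^3]$ contains at least $cR^4-CV_n$ eigenvalues of $\cA_n$. As $V_n$ is tight, the proof is complete.
\end{proof}

\section{Lemmas}\label{sec:lemmas}

We write $X\prec Y$, or $X=O_\prec(Y)$, if $\PP(|X|>n^{\ep'}Y)=O(n^{-s})$ for all $\ep',s>0$. For a vector $w$ with independent entries as in (a), we use the standard bound \cite[Lemma 2.7]{BS}
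\begin{equation}\label{qf}
\E|w^*Bw-\tr B|^s\le C_s\|B\|_F^s,\qquad s\ge2.
\end{equation}
For the resolvent $G$ of a Hermitian matrix and $z,z'\in\CC^+$, the identities $G(z')-G(z)=(z'-z)G(z')G(z)$ and $G^*G=\im G/\im z$ give
\begin{equation}\label{move}
|G(z')_{ij}-G(z)_{ij}|\le\frac{|z-z'|}{\im z}\Big(1+\frac{|z-z'|}{\im z'}\Big)\sqrt{\im G(z)_{ii}\im G(z)_{jj}}.
\end{equation}

The first lemma is a local law. Such laws are well known in regular spectral domains \cite{KY,FMPW,MM}. We need one with no regularity assumption, and we include a proof by a discrete form of the method of characteristics; see \cite{SW} for the continuous form.

\begin{lemma}\label{local}
Let $B$ be a nonrandom $d\times d$ Hermitian matrix, let $\tau_1,\dots,\tau_L$ be real, and suppose $d,L\le n^C$. Let $w_1,\dots,w_L$ be independent vectors satisfying \eqref{qf}. For $\omega_0\in\CC^+$ put
\[
M=(B-\omega_0)^{-1},\quad g=\tr M,\quad\sigma_l=\frac{\tau_l}{1+\tau_lg},\quad\omega_l=\omega_0+\sum_{k\le l}\sigma_k.
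\]
If $\im g\,\im\omega_L\ge n^\ep$ for some fixed $\ep>0$, then $G=(B+\sum_l\tau_lw_lw_l^*-\omega_L)^{-1}$ satisfies
\[
|\tr G-g|\prec\frac1{\im\omega_L},\qquad
|(G-M)_{ij}|\prec\Big(\frac{\im M_{ii}\im M_{jj}}{\im g\,\im\omega_L}\Big)^{1/2}.
\]
Here the $w_l$ are understood to have covariance $I$.
\end{lemma}

\begin{proof}
Put $r=\im g$, $\eta_l=\im\omega_l$, $q_l=1/(r\eta_l)$ and $h_l=r|\sigma_l|^2/\eta_l$. We have $|\sigma_l|\le1/r$ and $\im\sigma_l=-r|\sigma_l|^2$. Therefore
\[
\eta_{l-1}=(1+h_l)\eta_l,\qquad h_l\le q_l\le n^{-\ep}.
\]
Since $r\eta_0\le d$, it follows that
\begin{equation}\label{hs}
\sum_lh_l\le C\log n,\qquad\sum_{k\le l}h_k\eta_k^{-s}\le C_s\eta_l^{-s}\quad(s>0).
\end{equation}
Let $G_l=(B+\sum_{k\le l}\tau_kw_kw_k^*-\omega_l)^{-1}$, $e_l=\tr G_l-g$ and $\mu_{ij}=(\im M_{ii}\im M_{jj})^{1/2}$. Stop at the first $l$ for which $|e_l|>n^{\ep/10}/\eta_l$, or $|(G_l-M)_{ij}|>\mu_{ij}$ for some $i,j$.

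Consider a step $l$ before which the process has not stopped, and omit the index $l$ on $\sigma,w,\eta,q,h$. Let $R=G_{l-1}(1-\sigma G_{l-1})^{-1}$, which is the resolvent of the previous matrix at $\omega_l$. Put $Z=w^*Rw-\tr R$ and $e=\tr R-g$. The rank one formula gives
\begin{equation}\label{step}
G_l-G_{l-1}=\sigma(R^2-Rww^*R)+\frac{\sigma^2(Z+e)}{1+\sigma(Z+e)}\,Rww^*R-\sigma^2G_{l-1}R^2.
\end{equation}
As $\|\sigma G_{l-1}\|\le q$, we have
\[
\|R\|_F^2\le(1+Cn^{\ep/10}q)\,r/\eta,\qquad|e-e_{l-1}|\le C/\eta.
\]
By \eqref{qf}, $|Z|+|e|\prec\sqrt{r/\eta}$, so that $\sigma(Z+e)\prec\sqrt h$. Likewise $Z'=w^*R^2w-\tr R^2\prec\sqrt{r/\eta^3}$. Taking the trace of \eqref{step} and using $|\sigma|r\le1$, we find
\[
e_l-e_{l-1}=\big(\sigma^2Z\tr R^2-\sigma Z'\big)+\sigma^2(\tr R^2)\,e_{l-1}+O_\prec(h/\eta).
\]
The first term is a martingale difference whose $L^s$ norms are $O(\sqrt h/\eta)$. The second has modulus at most $h|e_{l-1}|+Ch/\eta$. By Burkholder's inequality and \eqref{hs}, up to and including the stopping step,
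\[
|e_l|\le\sum_{k\le l}h_k|e_{k-1}|+O_\prec(1/\eta_l).
\]
Since $\prod_{k<j\le l}(1+h_j)=\eta_k/\eta_l$, Gronwall's inequality and \eqref{hs} give $e_l\prec1/\eta_l$.

For the entries, the $i$-th row and column of $R$ have squared norm at most $C\im M_{ii}/\eta$. So the $(i,j)$ entry of the first term of \eqref{step} is a martingale difference with $L^s$ norms $O(\mu_{ij}\sqrt{hq})$. The entries of the other two terms are $O_\prec(\mu_{ij}h\sqrt q)$. Summing with \eqref{hs} gives $(G_l-M)_{ij}\prec\mu_{ij}\sqrt{q_l}$.

Both bounds are below the stopping thresholds by a power of $n$. Hence the probability of stopping is $O(n^{-s})$ for every $s$, and the lemma follows.
\end{proof}

\begin{lemma}\label{graph}
Let $w,w'$ be columns of $W,W'$ as in Theorem~\ref{entries}. Suppose that the matrices $B_1,\dots,B_k$, $k\ge2$, satisfy $\|B_l\|_F\le f$ and $|(B_l)_{ij}|\le\min(u_i,u_j)$, where $u$ is a vector with $\|u\|_2\le f$. Then $\E\prod_l(w^*B_lw-\tr B_l)$ changes by at most $C_k\|u\|_2^2f^{k-2}$ when $w$ is replaced by $w'$.
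\end{lemma}

\begin{proof}
Regard each $B_l$ as an edge with two ends. The moment--cumulant formula expresses the expectation as a sum over partitions of the $2k$ ends. Each block is a vertex carrying one summation index. By centering, no block is a singleton, and no block consists of just the two ends of one edge. Pair partitions give the same contribution for $w$ and $w'$.

Any other partition has a vertex of degree at least four, or two vertices of degree three. At each vertex, retain two ends belonging to different edges and discard the rest. We can arrange that at least two different edges lose an end. At a vertex of degree at least four, split four ends into two pairs, neither of which is a loop, and retain one pair. At a vertex of degree three, discard an end of the loop if there is one, and otherwise choose freely among three different edges.

Bound an edge with one retained end, of index $i$, by $u_i$, and an edge with no retained end by $\|u\|_2$. Each index now occurs in exactly two different factors. By the Cauchy--Schwarz inequality, the sum is at most the product of the $\ell^2$ norms of the factors. This product is at most $\|u\|_2^2f^{k-2}$.
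\end{proof}

\begin{lemma}\label{smooth}
There is an absolute constant $\gamma\in(0,1/10)$ with the following property. Let $\fc$ be admissible with $\de$ small, and let $|z_s|\le\de^{-4\gamma}$. Let $J$ be a set of at most five rows with $|\xi_j|\le C_0h$; these may be added rows equal to $0$. As a function of $(\xi_j)_{j\in J}$ on $[-C_0h,C_0h]^J$, $\Phi$ has $C^5$ norm $O(\de^{-1/20})$.
\end{lemma}

\begin{proof}
Remove the rows in $J$, and delete the other infinite rows, lowering $N$ accordingly. Let $\cA$, $\Theta$ and $G(z)=(\cA-z)^{-1}$ refer to what remains. On $U$, the function $\Theta$ has changed by $O(h)$.

Apply Lemma~\ref{local}, with $1/\de$ as the large parameter, to $B=-D$, $\tau_j=\de t_j$ and $\omega_0=N\de/(1-\de\zeta)-D$, where $\zeta\in\CC^+$. Then $g=\zeta-1/\de$, $\sigma_j=\xi_j/(1+\xi_j\zeta)$ and $\omega_L=\Theta(\zeta)$. Thus
\begin{equation}\label{conflaw}
\big|\tr G(\Theta(\zeta))+\de^{-1}-\zeta\big|\prec\frac1{\im\Theta(\zeta)}
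\qquad\text{if }\im\zeta\,\im\Theta(\zeta)\ge\de^{-\gamma}.
\end{equation}
In the variable $v=\zeta/(1-\de\zeta)$,
\[
\frac{\im\Theta}{\im v}=N\de^2-\sum_j\frac{\xi_j^2}{|1+(\de+\xi_j)v|^2},
\]
which is nondecreasing in $\im v$. Put $K=\de^{-\gamma}$. Start from the center of $U$ and add $\ii K$ to $v$. This gives a point $\zeta$ with $|\zeta|\asymp\im\zeta\asymp K$ and $\im\Theta(\zeta)\ge cK$. On the segment joining the center of $U$ to $\zeta$, we have $|\Theta'''|\le C(\sum\xi_j^4+N\de^4)\le C$. At the center, $\Theta,\Theta',\Theta''$ are bounded by Cauchy's estimates. Hence $|\Theta(\zeta)|\le CK^3$.

By \eqref{conflaw} and \eqref{move}, both $|\tr G(z_s)+\de^{-1}|$ and $\|G(z_s)\|_F^2=\im\tr G(z_s)/\im z_s$ are $O_\prec(K^C)$, with an absolute exponent. Let $W_J$ be the matrix with columns $w_j$, $j\in J$, and put
\[
\Omega_s=W_J^*G(z_s)W_J+\de^{-1}I.
\]
By \eqref{qf}, $\|\Omega_s\|\le K^C$ outside an event whose probability is smaller than any power of $\de$.

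Let $\Xi=\diag(\xi_j)_{j\in J}$. Restoring the rows in $J$ multiplies $\det(\cA-z_s)$ by $\prod_{j\in J}(1-t_j)\det(I+\Xi\Omega_s)$. The sign of the real factor is accounted for by $\nu$. So $Y_f$ increases by
\[
\frac1\pi\sum_sc_s\im\log\det(I+\Xi\Omega_s).
\]
Since $\im\Omega_s$ is almost surely positive definite, the determinant does not vanish for real $\Xi$. The branch is the continuous one that vanishes at $\Xi=0$, and the formula remains valid when some $\xi_j=-\de$.

The derivatives of order $l$ of this expression are polynomials of degree $l$ in the entries of $(\Omega_s^{-1}+\Xi)^{-1}$ and their conjugates. Choose $\gamma$ so that $K^{5C}\le\de^{-1/20}$. On the good event $\|\Xi\Omega_s\|\le1/2$, so these entries are at most $2K^C$. This gives the required bound on that event.

On the exceptional event we use
\[
\|(\Omega_s^{-1}+\Xi)^{-1}\|\le\frac{\|\Omega_s\|^2}{\lambda_{\min}(\im\Omega_s)}.
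\]
By admissibility and interlacing, all but at most one of the eigenvalues of $\cA$ are bounded in modulus by $|D|+C_0\de\sum|w_j|^2$, and $|D|\le\de^{-C}$. Also, the smallest singular value of an $(N-1)\times|J|$ standard Gaussian matrix has bounded negative moments of any fixed order when $N$ is large. Hence each fixed moment of the right side is at most a power of $1/\de$. This justifies differentiating under the expectation, and by the Cauchy--Schwarz inequality the exceptional event contributes $o(1)$.
\end{proof}

\end{document}
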